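\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\kk}{{\mathbf k}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\ep}{\varepsilon}

\title{Integrable and non-integrable higher pentagram maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

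\begin{document}
\maketitle

\begin{abstract}
We prove that the short-diagonal pentagram map is algebraically completely integrable in every dimension $d$. This holds for twisted $n$-gons with any $n$, and for closed $n$-gons whenever the map does not degenerate. We find the dimension of the invariant tori and the shift along them, and extend these results to long-diagonal maps. We also determine which of the general pentagram maps $T_{p,r}$ of Khesin and Soloviev are integrable. For coprime $p,r$ the map is algebraically integrable if $d=2$ or $\max(p,r)\le2$. In all other cases it has positive algebraic entropy on twisted $n$-gons for all large $n$.
\end{abstract}

\tableofcontents

\section{Introduction}

The pentagram map of R.~Schwartz \cite{Sch} replaces a plane polygon by the polygon cut out by its shortest diagonals. It is completely integrable on twisted polygons \cite{OST1} and on closed ones \cite{OST2,So}, and its invariant tori are Jacobians of spectral curves \cite{So}.

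Khesin and Soloviev \cite{KS1} extended the construction to $\PP^d$. Their map $T_{p,r}$ draws hyperplanes through every $p$th vertex of a polygon and intersects every $r$th of these hyperplanes. For the \emph{short-diagonal map} $T_{2,1}$ they found a Lax representation, assuming a scaling invariance which was then proved by Mar\'i Beffa \cite{MB}. They established algebraic-geometric integrability for $d=3$, but gave only a sketch for $d>3$. They also asked which of the maps $T_{p,r}$ are integrable.

Other integrable generalizations include the maps on corrugated polygons \cite{GSTV} and the dented maps \cite{KS2}. They were unified by Izosimov \cite{Iz} and by Izosimov and Khesin \cite{IK} in the class of \emph{long-diagonal maps}. Each such map has a Lax form, an invariant Poisson structure and commuting integrals. Liouville and algebraic integrability were left as a problem in \cite{Iz}. To our knowledge they have not been proved for generic polygons in dimension $d>3$. In the opposite direction, there is numerical evidence that $T_{3,1}$ is not integrable in 3D \cite{KS3}. Weinreich \cite{We} proved exponential degree growth for certain skew pentagram maps in the plane, which do not belong to the family $T_{p,r}$.

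In this paper we address both questions. We work over $\C$ and denote by $\cP_n$ and $\cC_n$ the spaces of twisted and of closed $n$-gons in $\PP^d$, $d\ge2$, modulo projective transformations. Call a birational map $T$ \emph{algebraically integrable of genus $g$} if its phase space is birational to a family of Jacobians of curves of genus $g$, and some iterate $T^\ell$ acts on each generic Jacobian by a translation. (We do not fix an origin in the fibres.)

\begin{thma}{\rm({\bf = Corollary \ref{cor:short}, Theorem \ref{thm:poisson}})}
In any dimension $d$ and for any $n$, the short-diagonal map on $\cP_n$ is Liouville integrable, and it is algebraically integrable of genus
$$
g=d\,\lfloor (n-1)/2\rfloor .
$$
On $\cC_n$ it is algebraically integrable of genus $g-d(d+1)/2$ for all odd $n\ge d+2$ and all even $n\ge 2d+2$. One can take $\ell=1$ for odd $n$ and $\ell=2$ for even $n$.
\end{thma}

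For $d=3$ these are the dimensions of tori found in \cite[Theorem B]{KS1}. The range of $n$ is sharp: for even $n\le 2d$ the image of a closed polygon lies in a hyperplane.

\begin{thma}{\rm({\bf = Theorems \ref{thm:main}, \ref{thm:shift}, \ref{thm:poisson}})}
Every long-diagonal map, as defined in Section \ref{sec:review}, is algebraically and Liouville integrable on $\cP_n$ for all $n$. It is algebraically integrable on $\cC_n$ for all large $n$. The genus and the translation are given by explicit formulas.
\end{thma}

Our third result answers the question of Khesin and Soloviev, with integrability understood in the algebraic sense. Recall that the dynamical degree $\lambda_1(T)=\lim_{t\to\infty}(\deg T^t)^{1/t}$ equals $1$ for algebraically integrable maps. Its logarithm is the algebraic entropy.

\begin{thma}{\rm({\bf = Theorem \ref{thm:class}})}
Let $p,r\ge1$ be coprime. If $d=2$ or $\max(p,r)\le2$, then $T_{p,r}$ is algebraically integrable on $\cP_n$ for all $n$. Otherwise $\lambda_1(T_{p,r})>1$ on $\cP_n$ for all $n\ge n_0(p,r)$.
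\end{thma}

In the second case the entropy is also positive on closed $n$-gons for infinitely many $n$ (Corollary \ref{cor:closed}). We do not prove this for all large $n$.

The proofs of Theorems A and B start from the Lax matrix of \cite{Iz} and regard its cokernel as a sheaf on a toric surface. This point of view is familiar from determinantal representations \cite{Be} and from dimer models \cite{GK,Fo}. Instead of constructing an inverse spectral transform, we examine one polygon with constant coefficients and count dimensions. This treats closed and twisted polygons together.

For Theorem C we bound $\lambda_1$ from below by passing to a simpler system, as in \cite{We}, and we use heights in the spirit of \cite{Ha}. The simpler system is a degeneration in which a rational map of degree at least $2$ is applied again and again to one variable.

\section{Review of pentagram maps in any dimension}\label{sec:review}

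a) \emph{Polygons.} A \emph{twisted $n$-gon} is a sequence $v_k\in\PP^d$, $k\in\Z$, with $v_{k+n}=Mv_k$ for a projective transformation $M$, the \emph{monodromy}. It is \emph{closed} if $M={\rm Id}$. We consider the spaces $\cP_n$ and $\cC_n$ up to birational equivalence. They are irreducible, of dimensions $nd$ and $d(n-d-2)$, where $n\ge d+2$ in the closed case. Any shift of the index $k$ is denoted by $Sh$. It has finite order on these spaces and commutes with all the maps below.

\medskip
b) \emph{General pentagram maps} \cite{KS1}. Let $\alpha_p$ send a polygon to the sequence of hyperplanes $P_k=(v_k,v_{k+p},\dots,v_{k+(d-1)p})$, which is a polygon in the dual space. Put $T_{p,r}=\alpha_r\circ\alpha_p$, that is,
$$
T_{p,r}v_k=P_k\cap P_{k+r}\cap\dots\cap P_{k+(d-1)r}.
$$
Since $\alpha_p^2=Sh$, this map is birational. Up to a shift, $T_{r,p}$ is both inverse and conjugate to $T_{p,r}$. If $p$ and $r$ have a common factor $i$, then $T_{p,r}$ acts as $T_{p/i,r/i}$ on $i$ separate subsequences of vertices. We therefore take $p,r$ coprime.

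\medskip
c) \emph{Long-diagonal maps} \cite{IK}. Choose disjoint progressions
$$
J_+=\{0,m,\dots,d_+m\},\qquad J_-=\{c,c+m,\dots,c+d_-m\},
$$
with $m,d_\pm\ge1$ and $d_++d_-=d$. For the same reason as above we require $\gcd(m,c)=1$. The corresponding \emph{long-diagonal map} is
$$
Tv_k={\rm span}(v_{k+j}: j\in J_+)\cap{\rm span}(v_{k+j}: j\in J_-).
$$
Up to a shift, $T_{2,1}$ is the case $m=2$, $c=1$, $d_+=\lceil d/2\rceil$. For $d=2$ and $p\neq r$, the map $T_{p,r}$ is the case $m=p$, $c=r$. We write $J=J_+\cup J_-$ and $c'=\max J_--\max J_+$.

\medskip
d) \emph{Dynamical degrees.} We use the product formula of \cite{DN}. If $T$ preserves a rational fibration, then $\lambda_1(T)$ is the maximum of the first dynamical degree on the base and the relative first dynamical degree along the fibres. In particular, $\lambda_1$ does not change under generically finite equivariant maps, and it equals $1$ for algebraically integrable maps.

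\section{Algebraic-geometric integrability in any dimension}

Fix a long-diagonal map $T$ and set
\begin{gather*}
\kappa=d\gcd(n,m)+\gcd(n,c)+\gcd(n,c'),\qquad g=\frac{nd-\kappa}2+1,\\
\ell={\rm lcm}\big(\gcd(n,m),\,\gcd(n,c),\,\gcd(n,c')\big).
\end{gather*}

\begin{theorem}\label{thm:main}
The map $T$ is algebraically integrable of genus $g$ on $\cP_n$ for every $n\ge1$. It is algebraically integrable of genus $g-d(d+1)/2$ on $\cC_n$ whenever there is an admissible set in the sense of Definition \ref{def:adm}, and in particular for all large $n$. In both cases $T^\ell$ is a translation, and so is $(T\circ Sh)^\ell$.
\end{theorem}

\begin{corollary}\label{cor:short}
For $T_{2,1}$ one has $g=d\lfloor (n-1)/2\rfloor$ and $\ell=\gcd(n,2)$. The statement about $\cC_n$ holds for odd $n\ge d+2$ and for even $n\ge2d+2$. For the remaining $n\ge d+2$ the image of a closed polygon, when defined, lies in a hyperplane.
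\end{corollary}

We treat both cases at once. In the \emph{twisted case}, let $Z$ be the space of twisted polygons together with a matrix $M\in GL_{d+1}$ representing the monodromy, modulo projective transformations, and put $\mu=0$. In the \emph{closed case}, let $Z=\cC_n$, $M={\rm Id}$ and $\mu=d+1$. Then
\begin{equation}\label{dimZ}
\dim Z=nd+1-\mu^2 .
\end{equation}

\subsection{The Lax matrix and its cokernel}\label{sec:lax}

Lift the vertices to vectors with $V_{k+n}=MV_k$. As $|J|=d+2$, there are $n$-periodic relations
\begin{equation}\label{rel}
(\cD V)_k:=\sum_{j\in J}a_{k,j}V_{k+j}=0 .
\end{equation}
For a generic polygon each relation is unique up to a factor and all $a_{k,j}\ne0$ (Lemma \ref{lem:generic}). Thus the coefficients are defined up to \emph{gauge transformations} $a_{k,j}\mapsto\beta_k\,a_{k,j}\,\beta'_{k+j}$ with periodic $\beta,\beta'$. Following \cite{Iz,IK}, split $\cD=\cD_++\cD_-$ according to $J=J_+\cup J_-$. The image polygon has the lift $V'=\cD_+V=-\cD_-V$.

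The \emph{Lax matrix} $L(x,y)=L_+(x)+yL_-(x)$ acts on vectors $(\psi_k)_{k\in\Z/n}$ by
$$
(L_+\psi)_k=\sum_{i=0}^{d_+}a_{k,mi}\,x^i\psi_{k+mi},\qquad
(L_-\psi)_k=\sum_{i=0}^{d_-}a_{k,c+mi}\,x^i\psi_{k+c+mi}.
$$
The sequence $t^k\psi_k$ is annihilated by $\cD$ if and only if $L(t^m,t^c)\psi=0$.

The monomials occurring in $L$ are the lattice points of the trapezoid $\Delta$ with vertices $(0,0)$, $(d_+,0)$, $(d_-,1)$, $(0,1)$. Let $X$ be its toric surface. It is a Hirzebruch surface ruled by $x$. Its boundary consists of the fibres $F_0,F_\infty$ over $x=0,\infty$ and the sections $E_0,E_\infty$ given by $y=0,\infty$. The entries of $L$ are sections of $\cO(H)$, where $H=d_+F_\infty+E_\infty$.

The group $G$ of $n$th roots of unity acts on $X$ by $(x,y)\mapsto(\omega^mx,\omega^cy)$. The action is free on the open torus. Away from the four corners, points of $E_0$ and $E_\infty$ have stabilizers of order $\gcd(n,m)$. For $F_0$ and $F_\infty$ the orders are $\gcd(n,c)$ and $\gcd(n,c')$. Let $\pi:X\to Y=X/G$ be the quotient map and put $e=\pi(1,1)$.

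The action of $\omega$ conjugates $L$ by ${\rm diag}(\omega^k)$, so $\det L$ is $G$-invariant. Its coefficients at the vertices of $n\Delta$ have the form $\pm\prod_ka_{k,j}\ne0$. Hence the curves
$$
\tilde C=\{\det L=0\}\subset X,\qquad C=\tilde C/G\subset Y
$$
avoid the corners.

Let $\cF$ be the sheaf with generators $\psi_k$ and relations $(L\psi)_k=0$:
\begin{equation}\label{res}
0\to\cO_X(-H)^n\to\cO_X^n\to\cF\to0 .
\end{equation}
It is pure of dimension one and supported on $\tilde C$. It is $G$-equivariant if we give $x,y,\psi_k$ the weights $m,c,-k$.

\begin{lemma}\label{lem:recover}
The equivariant sheaf $\cF$ determines $\cD$ up to a gauge transformation. Moreover, $H^0(\cF)$ is the regular representation of $G$, and $H^1(\cF)=0$.
\end{lemma}

\begin{proof}
The bundle $\cO(-H)$ has degree $-1$ on the fibres, so it has no cohomology. By (\ref{res}), $H^1(\cF)=0$ and the $\psi_k$ form a basis of $H^0(\cF)$. They have distinct weights and are therefore determined up to factors. The kernel of $H^0(\cO(H))\otimes H^0(\cF)\to H^0(\cF(H))$ is spanned by the $n$ relations $(L\psi)_k$. These also have distinct weights, so they too are determined up to factors.
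\end{proof}

\subsection{Test polygons}

To a set $\Sigma=\{\sigma_0,\dots,\sigma_d\}\subset\C^*$ we attach the \emph{test polygon} $V_k=(\sigma_0^k,\dots,\sigma_d^k)$. It satisfies (\ref{rel}) with coefficients independent of $k$, namely the coefficients of the Laurent polynomial
$$
f(t)=\det(\sigma_0^j,\dots,\sigma_d^j,t^j)_{j\in J}=P(t^m)+t^cQ(t^m).
$$
Here $P$ and $Q$ collect the terms from $J_+$ and from $J_-$.

\begin{definition}\label{def:adm}
The set $\Sigma$ is \emph{admissible} if all $d+2$ coefficients of $f$ are nonzero, $P$ and $Q$ are coprime, and
\begin{itemize}
\item in the twisted case, $f(\omega\sigma)\ne0$ for all $\sigma\in\Sigma$ and all $\omega\ne1$ in $G$;
\item in the closed case, $\Sigma$ is exactly the set of zeros of $f$ in $G$, and $f(\omega\sigma)\neq0$ for all $\sigma\in\Sigma$ and all $\omega\ne1$ with $\omega^\ell=1$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:adm}
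Admissible sets exist for all $n$ in the twisted case and for all large $n$ in the closed case. For the short-diagonal map they exist in the closed case for odd $n\ge d+2$ and for even $n\ge 2d+2$.
\end{proposition}

The proof is given in the Appendix. From now on we assume that an admissible set exists.

\begin{lemma}\label{lem:generic}
A generic polygon in $Z$ has the following properties.
\begin{enumerate}
\item The map $T$ is defined at it, the relations (\ref{rel}) are unique up to factors, all $a_{k,j}\ne0$, and $V_k,V_{k+m},\dots,V_{k+dm}$ are linearly independent.
\item The curve $\tilde C$ is reduced and $C$ is irreducible.
\item In the twisted case, the eigenvalues of $M$ are simple, and each is the multiplier of only a one-dimensional space of quasi-periodic solutions of $\cD$. In the closed case, $\dim\ker L(1,1)={\rm mult}_eC=d+1$.
\item The curve $C$ is smooth and transversal to the boundary at all points over which $\pi$ is ramified.
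\end{enumerate}
Properties 1--3 also hold for any fixed number of its images under $T$.
\end{lemma}

\begin{proof}
Properties 1--3 are open. For the closed case of 3 this follows from ${\rm mult}_eC\ge\dim\ker L(1,1)\ge d+1$. So it is enough to check them at the test polygon and to show that $T$ fixes its class.

Since $P,Q$ are coprime, $P(\sigma^m)\neq0$ for $\sigma\in\Sigma$. So the image $V'_k=(P(\sigma^m)\sigma^k)_{\sigma\in\Sigma}$ is equivalent to the test polygon. Two elements of $\Sigma$ with equal $m$th powers would have different $c$th powers, and would give a common root of $P$ and $Q$. Thus the $\sigma^m$ are distinct, and 1 follows from the Vandermonde determinant.

The matrix $L$ is circulant, so
$$
\det L=\prod_{\omega\in G}\big(P(\omega^mx)+\omega^cy\,Q(\omega^mx)\big).
$$
The factors define smooth irreducible curves, permuted transitively by $G$. The coefficients of $1,x,y$ show that these curves are distinct. This gives 2. At a point $(t^m,t^c)$, both the corank of $L$ and the multiplicity of $\tilde C$ equal the number of $\omega\in G$ with $f(\omega t)=0$. This gives 3.

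For 4, take a boundary divisor whose stabilizer has order $\nu>1$, with generator $\omega$. It suffices to find one polygon for which $C$ meets this divisor in distinct points. Choose any Laurent polynomial $\dot f$ with exponents in $J$ and deform the test polygon inside $Z$:
$$
V_k=\big(\sigma^k(1+\ep\, b_\sigma\,\omega^k)\big)_{\sigma\in\Sigma},\qquad b_\sigma=-\dot f(\sigma)/f(\omega\sigma).
$$
The new coefficients can be taken to depend only on $k$ mod $\nu$, with
$$
\sum\nolimits_j a_{k,j}t^j=f(t)+\ep\,\omega^k\dot f(t)+O(\ep^2).
$$
The exponents $j$ on the corresponding side of $\Delta$ are congruent mod $\nu$. Hence the restriction of $L$ to the divisor splits into $\nu$ circulant blocks of size $n/\nu$. Their symbols are $R+\ep\omega^k\dot R+O(\ep^2)$, where $R,\dot R$ are the parts of $f,\dot f$ on that side, written as polynomials in the toric coordinate $\xi$ of the divisor. The boundary points of $C$ are the $(n/\nu)$th powers of the roots of these symbols.

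A root $\xi_0$ of $R$ of multiplicity $i$ produces roots $\xi_0(1+\tau)$ with
$$
\tau^i\sim{\rm const}(\xi_0)\,\ep\,\omega^k\dot R(\xi_0),\qquad {\rm const}(\xi_0)\ne0 .
$$
The values of $\dot R$ at the roots of $R$ are arbitrary. For generic values the leading terms of all the $\tau$ are pairwise distinct. Then the $(n/\nu)$th powers are distinct for small $\ep\ne0$.
\end{proof}

\subsection{Properties of the spectral curve}

Let $S$ be a toric resolution of $Y$, blown up at $e$ in the closed case. The \emph{spectral curve} $\Gamma\subset S$ is the strict transform of $C$. By Lemma \ref{lem:generic}, the spectral curves of generic polygons are integral and belong to one complete linear system $|\Gamma|$.

\begin{proposition}\label{prop:curve}
The arithmetic genus of $\Gamma$ is $g_\Gamma=g-\mu(\mu-1)/2$. One has $\dim|\Gamma|+g_\Gamma=\dim Z$, and a generic member of $|\Gamma|$ is smooth.
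\end{proposition}

\begin{proof}
The character lattice of $Y$ is $\{(i,j): mi+cj\equiv0 \bmod n\}$. In this lattice the polygon $n\Delta$ has area $nd/2$, and its sides have lengths $d_\pm\gcd(n,m)$, $\gcd(n,c)$, $\gcd(n,c')$. Therefore
$$
\Gamma^2=nd-\mu^2,\qquad -K_S\cdot\Gamma=\kappa-\mu\ge1,
$$
where we used $\kappa\ge d+2$. The adjunction formula gives $g_\Gamma$.

The line bundle $N=\cO_\Gamma(\Gamma)$ has degree at least $2g_\Gamma-1$, so $H^1(N)=0$. Since $H^1(\cO_S)=0$, every section of $N$ extends to $S$, and $\dim|\Gamma|=h^0(N)=\Gamma^2+1-g_\Gamma$. Comparison with (\ref{dimZ}) proves the second claim.

Suppose that $\mathfrak m\subset\cO_\Gamma$ is the ideal of a base point of $|\Gamma|$. Then $h^0(\mathfrak mN)=h^0(N)$, and so $h^1(\mathfrak mN)=1$. Serre duality gives an injection of $\mathfrak mN$ into the dualizing sheaf $\omega_\Gamma$. It is an isomorphism, because $\chi(\mathfrak mN)\ge g_\Gamma-1=\chi(\omega_\Gamma)$. Hence $\mathfrak m$ is invertible and $\Gamma$ is smooth at this point. So a generic member is smooth along the base locus. It is smooth elsewhere by Bertini's theorem.
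\end{proof}

We do not yet know that a generic member of $|\Gamma|$ comes from a polygon. This is proved next.

\subsection{Invariant tori and the motion along them}

The sheaf $(\pi_*\cF)^G$ on $C$ is torsion-free of rank one, and it has $\chi=1$ by Lemma \ref{lem:recover}. It is the direct image of a torsion-free sheaf $\cL$ of rank one on $\Gamma$.

The last assertion needs proof only in the closed case. Near $e$ the sheaf is the cokernel of a $(d+1)\times(d+1)$ matrix vanishing at $e$. Pull this matrix back to $S$ and divide it by the equation of the exceptional curve $E$. The determinant of the result defines $\Gamma$, and we define $\cL$ locally by
$$
0\to\cO_S(E)^{d+1}\to\cO_S^{d+1}\to\cL\to0 .
$$
The direct image of $\cO_S(E)$ is the structure sheaf, and its higher direct images vanish. So pushing this sequence forward returns the original cokernel.

At a point of $\tilde C$ with a nontrivial stabilizer, $\tilde C$ is smooth by Lemma \ref{lem:generic} and $\cF$ is a line bundle. The character by which the stabilizer acts on its fibre is the \emph{label} of the point.

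\begin{definition}
The \emph{marked spectral curve} of a polygon is $\Gamma$ with the labels and, in the twisted case, with the set of eigenvalues of $M$. The \emph{spectral data} are the marked curve and the sheaf $\cL$.
\end{definition}

A given curve has finitely many markings, since the eigenvalues are $n$th powers of roots of $\det L(t^m,t^c)$.

\begin{theorem}\label{thm:spectral}
The map $Z\dashrightarrow|\Gamma|$ is dominant, so a generic spectral curve is smooth of genus $g_\Gamma$. The assignment of $\cL$ maps the polygons with a given generic marked curve birationally onto ${\rm Pic}^{g_\Gamma}(\Gamma)$.
\end{theorem}

\begin{proof}
The spectral data determine a generic polygon. Indeed, they determine $(\pi_*\cF)^G$. Its pull-back to $\tilde C$ differs from $\cF$ only at the labelled points, by a divisor prescribed by the labels. So $\cF$ is determined, and with it $\cD$, by Lemma \ref{lem:recover}. By property 3 of Lemma \ref{lem:generic}, the coordinates of $V$ are recovered as a basis of the periodic solutions of $\cD$, or as the solutions with the given multipliers.

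For an integral curve on a smooth surface, the torsion-free sheaves of rank one with a given $\chi$ form an irreducible variety whose dimension is the arithmetic genus \cite{AIK}. Hence, on a dense open subset of $Z$, the fibres of $Z\dashrightarrow|\Gamma|$ have dimension at most $g_\Gamma$. By Proposition \ref{prop:curve} the map must be dominant, its generic fibres have pure dimension $g_\Gamma$, and the generic $\Gamma$ is smooth. For a fixed marking the fibre injects into ${\rm Pic}^{g_\Gamma}(\Gamma)$, which is irreducible of the same dimension. Such an injection is birational.
\end{proof}

\begin{theorem}\label{thm:shift}
The map $T$ preserves the spectral curve and takes $\cF$ to $\cF(D)$, where $D=d_+F_\infty-E_0$. The map $T^\ell$ preserves the marking and tensors $\cL$ with the line bundle of the divisor
$$
\frac{\ell\, d_+}{\gcd(n,c')}\,\big(\Gamma\cap\pi(F_\infty)\big)-\frac{\ell}{\gcd(n,m)}\,\big(\Gamma\cap\pi(E_0)\big).
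$$
\end{theorem}

\begin{proof}
Mark the objects attached to the image polygon by primes. We first recall the refactorization argument of \cite{Iz,IK}. From $\cD'V'=0$ we get $(\cD'_-\cD_+-\cD'_+\cD_-)V=0$. The $k$th entry involves only the independent vectors $V_{k+c},V_{k+c+m},\dots,V_{k+c+dm}$, so the operator is zero. This means that $L'_-L_+=L'_+L_-$.

Put $\psi'=L_+\psi=-yL_-\psi$. The first expression shows that $\psi'_k$ has poles only on $F_\infty$, of order at most $d_+$. The second shows that it vanishes on $E_0$. So the $\psi'_k$ are sections of $\cF(D)$. They are not all zero, since $\det L_+(x)$ does not vanish identically on $\tilde C$. They satisfy
$$
L'\psi'=-yL'_+L_-\psi+yL'_-L_+\psi=0 .
$$
We obtain a nonzero equivariant map $\cF'\to\cF(D)$. As $G$ is transitive on the components of $\tilde C$, the image is supported on all of $\tilde C$. Hence $\tilde C'\supset\tilde C$, and the two curves are equal because they have the same class. Both sheaves are pure of rank one, so the map is injective. Since $D\cdot H=0$, both have Euler characteristic $n$. So the map is an isomorphism.

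Finally, near $\tilde C$ the divisor $\ell D$ is pulled back from $Y$. Twisting by it keeps the labels and changes $\cL$ as stated. The monodromy is preserved by $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $Z$ the claim follows from Theorems \ref{thm:spectral} and \ref{thm:shift}. A shift $Sh$ twists $\cF$ by a character of $G$. The $\ell$th power of this character is trivial on all stabilizers and descends to a line bundle on $\Gamma$. So $Sh^\ell$ is also a translation.

In the twisted case $\cP_n$ is the quotient of $Z$ by the rescalings of $M$, which respect all the constructions above. The condition ${\rm tr}\,M^2={\rm tr}\,M$ picks one point in each generic orbit. It involves only the marking, so the slice it defines is a union of fibres.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:short}]
Here $m=2$, $c=1$ and $c'=\pm1$, and we apply Proposition \ref{prop:adm}. For the test polygon the hyperplane $P_k$ has coordinates $\sigma^{-k}$ up to constant nonzero factors. So any $d$ consecutive hyperplanes meet in a point, and the two definitions of the map agree on $\cC_n$ as well. For even $n\le2d$ every vertex of the image lies in the span of the $n/2\le d$ vertices with even indices.
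\end{proof}

\section{Non-integrability of general pentagram maps}

\begin{theorem}\label{thm:class}
Let $p,r\ge 1$ be coprime. If $d=2$ or $\max(p,r)\le2$, the map $T_{p,r}$ is algebraically integrable on $\cP_n$ for all $n$. If $\max(p,r)\ge3$, there is $n_0(p,r)$ such that $\lambda_1(T_{p,r})>1$ on $\cP_n$ for all $d\ge3$ and $n\ge n_0(p,r)$.
\end{theorem}

The first statement follows from Theorem \ref{thm:main}, since $T_{1,1}=Sh$ and $T_{1,2}=T_{2,1}^{-1}\circ Sh$. In the second we may interchange $p$ and $r$. With $q=p-r$, it therefore suffices to consider two cases:
$$
\text{(I)}\quad q\ge2;\qquad\qquad\text{(II)}\quad q=-1,\ \ p\ge2 .
$$
Throughout this section $n$ is large compared to $p$ and $r$.

\subsection{Heights and reduction to 3D}

Let $\cX_d$ be the space of twisted $n$-gons in $\PP^d$ with diagonal monodromy, modulo diagonal transformations. It is a rational variety, generically finite over $\cP_n$. So $\lambda_1$ can be computed on $\cX_d$.

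For a field $\kk\supset\C$ and $u\in\kk(s)$, let $h(u)$ be the degree of $u$ as a rational function of $s$. For a tuple we take the maximum. A point over $\kk(s)$ is \emph{generic} if it lies on no hypersurface defined over $\C$. Birational maps defined over $\C$ take generic points to generic points. We use two elementary facts.
\begin{itemize}
\item For a generic $v\in\cX_d(\kk(s))$ and a rational function $\eta$ on $\cX_d$, one has $h(\eta(T^tv))\le{\rm const}\cdot\deg T^t$. If $v$ is a generic line, the coordinates of $T^tv$ have height comparable to $\deg T^t$.
\item If $u\in\kk(\ep)(s)$ has a limit $\bar u\in\kk(s)$ as $\ep\to0$, then $h(\bar u)\le h(u)$.
\end{itemize}

\begin{lemma}\label{lem:dim}
For fixed $p,r,n$ the number $\lambda_1(T_{p,r})$ is a non-decreasing function of $d\ge3$.
\end{lemma}

\begin{proof}
Let $(\bar V_k)$ be a generic line in $\cX_{d-1}$, with diagonal hyperplanes $\bar P_k$. Put $V_k=(\bar V_k,\ep^kz_k)$, where $z$ is a quasi-periodic sequence of new indeterminates. Divide the last coordinate by $\ep^k$ and let $\ep\to0$. The vectors spanning $P_k$ tend to $(\bar V_k,z_k)$ and $(\bar V_{k+ip},0)$, $1\le i\le d-1$. So, to leading order in each entry,
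$$
P_k=(\bar P_{k+p},\,\ep^{-k}z'_k),\qquad z'_k=-\bar P_{k+p}(\bar V_k)/z_k\ne0 .
$$
The same argument for the second step gives
$$
(T_{p,r}V)_k=\big((T_{p,r}\bar V)_{k+p},\ \ep^{k+(d-1)r}z''_k\big),\qquad z''_k\ne0 .
$$
Up to a diagonal transformation this has the original form, so we can iterate. Thus, up to a shift, the coordinates of $T_{p,r}^t\bar V$ are limits of coordinates of $T_{p,r}^tV$. The claim follows from the two facts above.
\end{proof}

The next lemma says that feedback with a long delay cannot stop the growth produced by a map of degree at least two.

\begin{lemma}\label{lem:delay}
Fix rational functions $F(\eta,u)$ and $U_1(\eta,u),\dots,U_l(\eta,u)$ over $\C$, where $u$ is a tuple and $F$ has degree at least $2$ in $\eta$. There is $N$ with the following property. Let $\eta_{t+1}=F(\eta_t,u_t)$ in $\kk(s)$, with $h(\eta_0)=1$ and each pair $(\eta_t,u_t)$ generic. Suppose that each entry of $u_t$ either lies in $\kk$ or is a $\kk$-multiple of some $U_i(\eta_\tau,u_\tau)$ with $\tau\le t-N$. Then $h(\eta_t)\ge(3/2)^t$.
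\end{lemma}

\begin{proof}
There is a constant $K\ge1$, depending only on $F$ and the $U_i$, such that
$$
h(\eta_{t+1})\ge2h(\eta_t)-Kh(u_t),\qquad h(U_i(\eta_t,u_t))\le K\big(h(\eta_t)+h(u_t)\big).
$$
For the first inequality, clear denominators in $s$. Any common factor of the numerator and denominator of $F(\eta_t,u_t)$ divides the resultant with respect to $\eta$. This resultant is nonzero and has degree $O(h(u_t))$ in $s$.

Take $N$ with $(3/2)^N\ge4K^2$. We show by induction that $h(u_t)\le h(\eta_t)/(2K)$, which implies $h(\eta_{t+1})\ge\frac32h(\eta_t)$. For $t<N$ we have $h(u_t)=0$. For $t\ge N$ the induction hypothesis gives
$$
h(u_t)\le2Kh(\eta_{t-N})\le2K(2/3)^Nh(\eta_t)\le h(\eta_t)/(2K).\qedhere
$$
\end{proof}

\subsection{Explicit formulas for a degenerate 3D map}

Let $d=3$ and identify $\PP^3$ with its dual by the form $x_0x'_1-x_1x'_0+x_2x'_3-x_3x'_2$. We study $\alpha_p\circ\alpha_r$, which has the same dynamical degree as $T_{p,r}$. We use centered indices, so that $\alpha_r$ produces the planes $(v_{k-r},v_k,v_{k+r})$.

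Put $\varphi(k)=2k+r$ for $k\equiv0$, $\varphi(k)=2k-r$ for $k\equiv r$, and $\varphi(k)=2k$ otherwise. All congruences are mod $n$. In both cases (I) and (II) we have $2p>r$, and therefore
\begin{equation}\label{phi}
\varphi(k+p)>\varphi(k),\qquad \varphi(k+r)\ge\varphi(k)\ \text{ with equality exactly for } k\equiv0 .
\end{equation}
A polygon has \emph{type} $\pm$ if
$$
v_k=(1:a_k:\ep^{\pm\varphi(k)}z_k:\ep^{\pm\varphi(k)}z_kb_k),
$$
where $a,b,z$ are quasi-periodic sequences with finite nonzero limits as $\ep\to0$. We denote the limits by the same letters and assume that they are generic. For a polygon of type $+$ set
$$
A_j=a_{j+r},\qquad B_j=b_{-j},\qquad
\eta=\frac{z_r}{z_0}\,\gamma(A)\gamma(B),\quad\text{where }\ \gamma(A)=\frac{A_{-r}-A_r}{A_0-A_r}.
$$
Since $\varphi(0)=\varphi(r)$, the quantity $\eta$ is the limit of a rational function on $\cX_3$.

\begin{proposition}\label{prop:model}
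The map $\alpha_p\circ\alpha_r$ preserves type $+$, and in the limit it acts on $(A,B,\eta)$ as follows. Define $\hat A_0$ by
\begin{equation}\label{flip}
\frac{\hat A_0-A_0}{\hat A_0-A_{-r}}=\frac{\eta}{\gamma(A)} .
\end{equation}
Let $\hat A$ be the quasi-periodic sequence with this entry and with $\hat A_j=A_j$ for $j\not\equiv0$. Define $\hat B$ in the same way. Then
$$
A_j\mapsto\hat A_{j-q},\qquad B_j\mapsto\hat B_{j-q},\qquad \eta\mapsto\eta\,\Phi(\hat A)\,\Phi(\hat B),
$$
where
\begin{equation}\label{Phi}
\Phi(A)=\frac{(A_{-r}-A_0)(A_r-A_{-q})(A_{-p}-A_{r-q})}{(A_{-r}-A_r)(A_0-A_{-p})(A_{-q}-A_{r-q})} .
\end{equation}
This limit map is birational.
\end{proposition}

\begin{proof}
A point $v_l$ of type $+$ lies on a plane $v'_k$ of type $-$ if and only if
$$
(a_l-a'_k)+\ep^{\varphi(l)-\varphi(k)}z_lz'_k(b_l-b'_k)=0 .
$$
In the limit this reads $a'_k=a_l$ if $\varphi(l)>\varphi(k)$, and $b'_k=b_l$ if $\varphi(l)<\varphi(k)$. The three limiting equations for each plane below are linear in $(1,a'_k,z'_k,z'_kb'_k)$. They have a unique solution, whose entries are nonzero, so they determine the limit of the plane.

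Let $v'=\alpha_rv$ and $v''=\alpha_pv'$. By (\ref{phi}),
$$
a'_k=a_{k+r}\ \ (k\not\equiv0),\qquad b'_k=b_{k-r}\ \ (k\not\equiv r),\qquad a''_k=a'_{k-p},\qquad b''_k=b'_{k+p},
$$
and
\begin{equation}\label{zz}
z_lz'_k=-\frac{a_l-a'_k}{b_l-b'_k},\qquad z'_kz''_k=-\frac{a'_k-a''_k}{b'_k-b''_k}.
\end{equation}
The first equation in (\ref{zz}) holds for $l=k$, and also for $(l,k)=(r,0)$ and $(0,r)$.

Put $\hat A_j=a'_j$ and $\hat B_j=b'_{r-j}$. The formulas for the new $A$ and $B$ follow. Dividing the equation for $(l,k)=(r,0)$ by the one for $(0,0)$ gives (\ref{flip}). The equations for $(0,r)$ and $(r,r)$ give its analogue for $B$.

Next, (\ref{zz}) yields
$$
\frac{z''_k}{z_k}=\frac{(a'_k-a''_k)(b_k-b'_k)}{(a_k-a'_k)(b'_k-b''_k)} .
$$
Taking $k=r$ and $k=0$, we get
$$
\frac{z''_r}{z''_0}=\frac{z_r}{z_0}\cdot
\frac{(A_r-A_{-q})(A_{-r}-\hat A_0)}{(A_0-A_r)(\hat A_0-A_{-p})}\cdot
\frac{(B_r-B_{-q})(B_{-r}-\hat B_0)}{(B_0-B_r)(\hat B_0-B_{-p})} .
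$$
Multiplying by the values of $\gamma$ on the new sequences gives the formula for $\eta$.

To invert the map, read off $\hat A,\hat B$, then find $\eta$, and then find $A_0,B_0$ from (\ref{flip}). The $z_k$ are then recovered from the formula for $z''_k/z_k$. In particular, generic limits stay generic.
\end{proof}

\begin{remark}
For $(p,r)=(2,1)$ all factors in (\ref{Phi}) cancel and $\Phi\equiv1$. So $\eta$ is conserved by the short-diagonal map, and the growth found below does not occur for it.
\end{remark}

\subsection{Growth of degrees}

\begin{proof}[Proof of Theorem \ref{thm:class}]
By Lemma \ref{lem:dim} we may take $d=3$. Start the map of Proposition \ref{prop:model} with $\eta_0=s$, and let all other initial data be independent indeterminates in $\kk$. It suffices to show that $h(\eta_t)$ grows exponentially along a subsequence.

\medskip
\emph{Case} (I). The new value of $\eta$ depends on $\eta$ and on the tuple $u$ of entries $A_j,B_j$ with $j\in\{0,\pm r,-p,-q,r-q\}$. By (\ref{flip}),
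$$
\frac{\hat A_0-A_{-p}}{\hat A_0-A_{-r}}=1+\frac{A_{-r}-A_{-p}}{A_{-r}-A_0}\left(\frac{\eta}{\gamma(A)}-1\right).
$$
This is a linear function of $\eta$ with both coefficients nonzero. Since $q\ge2$ is coprime to $r$, we have $r\ne q$, so $\hat A_0$ enters no other factor of $\Phi(\hat A)$. Hence the new value is
$$
F(\eta,u)=\frac{c_0\,\eta}{(1+c_1\eta)(1+c_2\eta)}
$$
with nonzero rational functions $c_i(u)$. It has degree $2$ in $\eta$.

An entry modified at time $\tau$ has index $j\equiv q(t-\tau)$ at time $t$. None of the six indices listed above is a positive multiple of $q$. So such an entry can occur in $u_t$ only if $q(t-\tau)\ge n-p$. For large $n$, Lemma \ref{lem:delay} applies with $U_1=\hat A_0$ and $U_2=\hat B_0$. It gives $\lambda_1\ge3/2$.

\medskip
\emph{Case} (II). Now $r=p+1$ and the modified entries return too soon, so we degenerate once more. Number the entries of $A$ and $B$ once and for all, so that $A_t,B_t$ are modified at time $t$. Choose an $n$-periodic set $\Lambda\subset\Z$, containing $r$, whose gaps lie between $3r$ and $6r$. Define
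$$
w(k)=\begin{cases}
2k+p,& k\in\{j-p,\ j+1-p\}\text{ for some }j\in\Lambda,\\
2k-p,& k\in\{j,\ j+1\}\text{ for some }j\in\Lambda,\\
2k&\text{otherwise.}
\end{cases}
$$
The first two cases are disjoint because $p\ge2$. We have $w(k)>w(k-r)$ for all $k$. Also $w(k)\ge w(k-p)$, with equality exactly for $k\in\Lambda\cup(\Lambda+1)$.

Multiply the initial $A_k,B_k$ by $\delta^{-w(k)}$ and let $\delta\to0$. Then $A_{k-r}/A_k\to0$, and $X_k=\lim A_{k-p}/A_k$ is nonzero only for $k\in\Lambda\cup(\Lambda+1)$. Let $X^*_k$ be the same limit for $B$. Equation (\ref{flip}) gives $\hat A_t/A_t\to1/(1-\eta_t)$, so the orders in $\delta$ are preserved. By (\ref{Phi}), the step at time $t$ becomes
$$
\hat X_t=X_t(1-\eta_t),\qquad \hat X_{t+p}=\frac{X_{t+p}}{1-\eta_t},\qquad
\eta_{t+1}=\eta_t\,\frac{(1-X_{t+r})(1-X^*_{t+r})}{(1-\hat X_t)(1-\hat X^*_t)},
$$
with the same rule for $X^*$. Each step is birational in $\eta$ and the nonzero $X_k,X_k^*$, so these stay generic.

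Fix $j\in\Lambda$ and consider the steps $t=j-r,\dots,j+1$, which we call a \emph{passage}. Different passages do not overlap, and nothing changes between them. Let $\eta$, $x_1=X_j$ and $x_2=X_{j+1}$ be the values before the passage. Then $\eta$ takes in turn the values
\begin{align*}
\eta^{(1)}&=\eta\,(1-x_1)(1-x_1^*),&
\eta^{(2)}&=\eta^{(1)}(1-x_2)(1-x_2^*),\\
\eta^{(3)}&=\frac{\eta^{(2)}}{(1-\tilde x_1)(1-\tilde x_1^*)},&
\eta^{(4)}&=\frac{\eta^{(3)}}{(1-\tilde x_2)(1-\tilde x_2^*)} .
\end{align*}
Here
$$
\tilde x_1=x_1\,\frac{1-\eta^{(2)}}{1-\eta^{(1)}},\qquad
\tilde x_2=x_2\,\frac{1-\eta^{(3)}}{1-\eta^{(2)}}
$$
are the values of $X_j,X_{j+1}$ after the passage, and similarly with stars.

Regard $\eta^{(4)}$ as a function of $\eta$ and look at the point where $\eta^{(1)}=1$. There $\eta^{(2)}=(1-x_2)(1-x_2^*)\ne0,1$. So $\tilde x_1$ and $\tilde x_1^*$ have simple poles, and $\eta^{(3)}$ has a double zero. At the same point
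$$
\tilde x_2=\frac{x_2}{x_2+x_2^*-x_2x_2^*}\ne1,
$$
and likewise $\tilde x_2^*\ne1$. Thus $\eta^{(4)}$ has a double zero, and its degree in $\eta$ is at least $2$.

The values $\tilde x_i,\tilde x_i^*$ are next used in the passage of $j+n$, which comes at least $n/(6r)$ passages later. For large $n$, Lemma \ref{lem:delay} applies to the sequence of passages. Since passages start at most $6r$ steps apart, we obtain $\lambda_1\ge(3/2)^{1/(6r)}$.
\end{proof}

\section{Ramifications: symplectic leaves and closed polygons}

\subsection{Liouville integrability}

\begin{theorem}\label{thm:poisson}
Every long-diagonal map preserves a rational Poisson structure of rank $2g$ on $\cP_n$ and has $nd-g$ independent rational integrals in involution.
\end{theorem}

The structure is written in separated variables, as in \cite{KP} and \cite[Section 7.2]{KS1}. We do not compare it with the structure of \cite{Iz}.

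\begin{proof}
We first work on $Z$. Let $\mathbb T\subset Y$ be the open torus and $\Omega=d\log x\wedge d\log y$. By Pick's formula, $\det L$ has $g$ interior coefficients. Let $\beta$ be the collection of its boundary coefficients, up to a common factor. A generic $\cL$ is the bundle of a unique divisor $p_1+\dots+p_g$ with $p_i\in\mathbb T$. Conversely, $\beta$ and $g$ generic points of $\mathbb T$ determine the interior coefficients by linear equations. By Theorem \ref{thm:spectral}, $(\beta,p_1,\dots,p_g)$ are local coordinates at a generic point of $Z$.

Define the Poisson structure by taking $\beta$ as Casimirs and $\sum_i\Omega(p_i)$ as the symplectic form on the leaves. When the curve is fixed, each $p_i$ moves along it, and this form vanishes. So the fibres of $Z\dashrightarrow|\Gamma|$ are Lagrangian in the leaves, and the functions on $|\Gamma|$ commute.

To prove invariance we use Mumford's trace argument \cite{Mu}. Let $\mathcal Y\to U$ be the family of spectral curves over a small generic open subset of a leaf. The curves meet the boundary transversally at fixed points. Near such a point take coordinates $\xi_1,\xi_2$ vanishing there, with the boundary given by $\xi_2=0$. Then $\Omega$ is a unit times $d\xi_1\wedge d\xi_2/\xi_2=d(\xi_1/\xi_2)\wedge d\xi_2$, and $\xi_1/\xi_2$ is holomorphic on $\mathcal Y$. So $\Omega$ pulls back to a holomorphic form on $\mathcal Y$ which restricts to zero on the boundary sections.

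By Theorem \ref{thm:shift} there is a meromorphic function on $\mathcal Y$ whose divisor is $\sum p'_i-\sum p_i$ plus a combination of boundary sections. If it is constant on the curves, then $\sum p'_i=\sum p_i$ and there is nothing to prove. Otherwise it defines a finite map $\mathcal Y\to U\times\PP^1$. The trace of $\Omega$ is a holomorphic $2$-form on $U\times\PP^1$, so it is pulled back from $U$. Its restrictions to $U\times\{0\}$ and $U\times\{\infty\}$ therefore agree. This gives $\sum\Omega(p'_i)=\sum\Omega(p_i)$.

Rescalings of $M$ act on $\mathbb T$ by translations. They preserve $\Omega$ and move $\beta$ nontrivially. So the Poisson structure descends to $\cP_n$ with the same rank, and $\dim|\Gamma|-1=nd-g$ independent integrals remain.
\end{proof}

\begin{remark}
A generic real polygon, twisted or closed, has real spectral data. Under the hypotheses of Theorem \ref{thm:main}, its orbit under $T^\ell$ is therefore the orbit of a translation on the real points of ${\rm Pic}^{g_\Gamma}(\Gamma)$. These form a finite union of compact tori, so the real motion is quasi-periodic.
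\end{remark}

\subsection{Non-integrability on closed polygons}

\begin{corollary}\label{cor:closed}
Let $d\ge3$, let $p,r$ be coprime with $\max(p,r)\ge3$, and let $n\ge n_0(p,r)$. Then $\lambda_1(T_{p,r})>1$ on $\cC_{nN}$ for all sufficiently large $N$.
\end{corollary}

\begin{proof}
Twisted $n$-gons with a given diagonal monodromy $M$ form a copy of $(\PP^d)^n$. For $M$ in a dense open set, the construction of $T_{p,r}$ defines a birational map $T_M$ of this variety. By Theorem \ref{thm:class} and the product formula, $\lambda_1(T_M)>1$ at the generic point of this set.

Xie \cite{Xie} proved that in a flat projective family of dominant rational self-maps of varieties, the dynamical degrees are lower semicontinuous in the Zariski topology. Hence $\lambda_1(T_M)>1$ on a dense open set of matrices $M$. For all large $N$ this set contains a matrix with $M^N={\rm Id}$.

The polygons with this monodromy form an invariant subvariety of the space $(\PP^d)^{nN}$ of closed $nN$-gons. Restricting the formulas for the iterates does not increase their degrees, so $\lambda_1>1$ on $(\PP^d)^{nN}$. This space is birational to $\cC_{nN}\times PGL_{d+1}$, and the map acts on the second factor by translations. By the product formula, $\lambda_1$ has the same value on $\cC_{nN}$.
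\end{proof}

\begin{problem}
Do these maps have positive algebraic entropy on $\cC_n$ for all large $n$? What are their exact dynamical degrees?
\end{problem}

\section{Appendix: existence of admissible sets}

\begin{proof}[Proof of Proposition \ref{prop:adm}]
Consider $W(t_0,\dots,t_{d+1})=\det(t_i^j)_{0\le i\le d+1,\,j\in J}$, so that $f(t)=W(\sigma_0,\dots,\sigma_d,t)$. We claim that the only cosets of codimension-one subtori on which $W$ vanishes are the diagonals $t_i=t_k$.

Such a coset gives a binomial factor of $W$. Its Newton segment is a Minkowski summand of the Newton polytope of $W$, and so is parallel to an edge. That polytope is a permutohedron, so the coset has the form $t_i=\omega t_k$. The vectors $(t^j)_{j\in J}$ span $\C^{d+2}$. Hence $W$ vanishes on this coset only if rows $i$ and $k$ are proportional, that is, only if $\omega^j$ is constant on $J$. Then $\omega^m=\omega^c=1$, so $\omega=1$, as claimed.

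\emph{Twisted case.} For generic $\Sigma$ the coefficients of $f$ are nonzero. The map $\Sigma\mapsto[f]\in\PP^{d+1}$ has finite fibres, since $\Sigma$ consists of roots of $f$. So it is dominant, and $P,Q$ are generically coprime. By the claim, for each fixed $\omega\ne1$ we have $f(\omega\sigma_i)\ne0$ generically. Thus a generic $\Sigma$ is admissible.

\emph{Closed case, large $n$.} By Laurent's theorem \cite{La}, the points of $\{W=0\}$ whose coordinates are roots of unity lie in finitely many cosets of subtori contained in $\{W=0\}$. By the claim, each of these cosets either lies in a diagonal $t_{d+1}=t_i$ or projects into a hypersurface in the space of $(t_0,\dots,t_d)$. So, outside a fixed hypersurface, a set $\Sigma$ of roots of unity contains all roots of unity at which $f$ vanishes.

Since $\ell$ divides $mcc'$, the other conditions of Definition \ref{def:adm} also hold outside a hypersurface independent of $n$. For large $n$ the set $G^{d+1}$ is not contained in the union of these two hypersurfaces.

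\emph{Closed case, short-diagonal map.} Here $J=\{0,\dots,d+1\}$, so $f$ is proportional to $\prod_{\sigma\in\Sigma}(t-\sigma)$ and has no zeros outside $\Sigma$. Take $\Sigma=\{1,\zeta,\dots,\zeta^d\}$ with $\zeta=\exp(2\pi\sqrt{-1}/n)$. Up to nonzero factors the coefficients of $f$ are the Gaussian binomial coefficients $\binom{d+1}{j}_\zeta$, which are nonzero for $n\ge d+2$. The polynomials $P(t^2)$ and $tQ(t^2)$ are the even and odd parts of $f$. So the remaining conditions amount to $\Sigma\cap(-\Sigma)=\emptyset$. This holds for all odd $n$ and for even $n\ge2d+2$.
\end{proof}

\end{document}
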